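\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\Df}{\mathfrak{D}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[The least non-split prime in a function field]{The least non-split prime in a function field:\\ beyond the Riemann hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11R58; Secondary 11G20, 11R42, 11R44.}

\begin{abstract}
Let $K$ be a separable extension of degree $l\geq 2$ of a fixed global function field, with discriminant of norm $d_K$. The Riemann hypothesis for curves shows that some prime of norm $O((1+l^{-1}\log d_K)^2)$ does not split completely in $K$. We lower the exponent to $3/2$, uniformly in $l$ and with no condition on the Galois group or the ramification. We also lower the constant $2$ in Littlewood's bound for the residue of the zeta function of $K$. Both results come from a bound for the number of points on a curve over two finite fields at once, and in that bound the exponent $3/2$ is optimal.
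\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical Background}
For nearly seventy years, the best exponent in the problem of the least quadratic non-residue modulo a prime $p$ was that of Burgess's bound $p^{1/(4\sqrt e)+o(1)}$ \cite{Bu}. Under the generalized Riemann hypothesis (GRH), Ankeny \cite{An} had obtained $O(\log^2p)$. Recent work has brought the two much closer. The zero-free half-plane of \cite{OAI} gives a fixed power of $\log p$, and a proof of GRH for Dirichlet $L$-functions has been announced \cite{Al}.

The expected answer, however, is $(\log p)^{1+o(1)}$. Further work under GRH has improved Ankeny's constant but not his exponent (see \cite{LLS}), and smaller bounds have required hypotheses on the correlations between zeros (see \cite{KLM}). The main open question is therefore whether the exponent $2$ can be lowered.

\subsection{Generalization}
Let $K$ be a number field of degree $l$ and discriminant $d_K$, and let $\N$ be the least prime that does not split completely in $K$. Vaaler and Voloch \cite{VV} bounded $\N$ by roughly $d_K^{1/(2(l-1))}$. Li \cite{Li} halved this exponent for large $l$, and his method was extended to other base fields and refined in \cite{MP} and \cite{Za}. Zero-free half-planes for all Dedekind zeta functions \cite{CT}, \cite{Liu} now give a power of $\log d_K$ (see \cite{FSW}). The limit of this line of work is the bound of K. Murty \cite{Mu}, who showed under GRH that
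\begin{equation}\label{murty}
\N\ll\left(\frac{\log d_K}{l-1}\right)^2 .
\end{equation}

We shall go past (\ref{murty}) in the setting where the Riemann hypothesis has long been a theorem. Fix a global function field $F$, with field of constants $k=\F_q$ of characteristic $p$. The reader may keep $F=\F_q(t)$ in mind. A prime $P$ of $F$ has norm $|P|=q^{\deg P}$. From now on $K/F$ is a separable extension of degree $l\geq2$, $d_K$ is the norm of its discriminant, and $\N$ is the least norm of a prime of $F$ that does not split completely in $K$.

Suppose that $K$ also has field of constants $k$, which is the only difficult case. Let $g$ be its genus, and put
$$n=1+\frac{2g}{l}.$$
By the Riemann--Hurwitz formula, $n=l^{-1}\log_qd_K+O(1)$. For $Q$ a power of $q$, let $N(Q)$ be the number of $\F_Q$-points on the smooth projective curve $X$ with function field $K$. Weil's theorem gives
\begin{equation}\label{weil}
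|N(Q)-Q-1|\leq 2g\sqrt Q\leq l\,n\sqrt Q .
\end{equation}
If all primes of norm at most $Q$ split completely, then $N(Q)$ is about $lQ$. Hence $\N\ll n^2$, which is the analogue of (\ref{murty}). We know of no smaller exponent in the published literature. As we recall in \S 4, one cannot do better by counting points over an arbitrary single field $\F_Q$ with $Q$ a little below $n^2$. We shall use two fields together.

\subsection{On residues}
Littlewood \cite{Lit} showed under GRH that
$$L(1,\chi)\leq(2+o(1))e^\gamma\log\log m$$
for a quadratic character $\chi$ of conductor $m$, where $\gamma$ is Euler's constant. His factor $2$ is Ankeny's exponent in another form, and it is expected that the right factor is $1$ (see \cite{GS}). For residues of Dedekind zeta functions, see \cite{Li} for unconditional bounds and \cite{CK} for the analogue of Littlewood's bound. In our setting, let $\kappa_K$ and $\kappa_F$ be the residues of $\zeta_K(s)$ and $\zeta_F(s)$ at $s=1$. Littlewood's argument and (\ref{weil}) give
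\begin{equation}\label{littlewood}
\kappa_K\leq\kappa_F\big((2+o(1))e^\gamma\kappa_F\log n\big)^{l-1}
\end{equation}
as $n\to\infty$. By the class number formula, this is also a bound for the class number of $K$.

\subsection{Statement of Results}
Our main result is the following.

\begin{thm}\label{main}
Let $F$ be a global function field. For every separable extension $K/F$ of degree $l\geq2$,
$$\N\ll\left(1+\frac{\log d_K}{l}\right)^{3/2},$$
where the implied constant depends only on $F$. In fact, some prime of $F$ satisfying this bound lies below a prime of $K$ with residue degree greater than $1$.
\end{thm}

The extension need not be Galois or tame, its Galois group may be any finite group, and $l$ may be arbitrarily large compared with $n$. By the last assertion, ramified primes are not what makes the bound true.

\begin{rmk}
Let $\Phi(t,y)\in\F_q[t,y]$ be irreducible, separable of degree $l\geq2$ in $y$, and of degree $m\geq1$ in $t$. Its genus is at most $(l-1)(m-1)$. Hence there is an irreducible $P(t)$ of degree at most $\frac32\log_qm+O(1)$ modulo which $\Phi$ is not a product of $l$ distinct linear factors. This bound does not involve $l$.
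\end{rmk}

Throughout the paper, we put
$$c=\frac1{40p}.$$
Our second result shows that the constant in (\ref{littlewood}) is not the right one.

\begin{thm}\label{residue}
Suppose that $K$ has field of constants $k$ and that $n\geq q$. Then, uniformly in $l$,
$$\kappa_K\leq\kappa_F\left(\left(2\Big(\frac34\Big)^{c}+O\Big(\frac1{\log n}\Big)\right)e^\gamma\kappa_F\log n\right)^{l-1}.$$
\end{thm}

We deduce both theorems in \S 3 from the next one. Note that the trivial bound for $N(Q)$ is $(1+o(1))lQ$, and that (\ref{weil}) does not improve on it when $Q$ is much smaller than $n^2$.

\begin{thm}\label{twofields}
There is a constant $C$, depending only on $F$, with the following property. Suppose that $K$ has field of constants $k$, and let $Q$ and $Q'$ be powers of $q$ with
$$Q\geq Cn^{3/2}\qquad\text{and}\qquad Q'\geq CQ.$$
Then $N(Q)<(1-c)lQ$ or $N(Q')<(1-c)lQ'$.
\end{thm}

Thus a positive proportion of the primes of degree $d$ fail to split completely, for all but $O(1)$ of the integers $d\geq\frac32\log_qn$. In \S 4 we show that the exponent in Theorem \ref{twofields} is the true one.

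\begin{thm}\label{sharp}
Let $F=\F_q(t)$, and let $Q<Q'$ be powers of $q$ with $Q'\leq Q^2/q^6$. There is an extension $K/F$ of degree $l=p$, with field of constants $k$, such that
$$N(Q)=lQ+1,\qquad N(Q')=lQ'+1,\qquad n\ll(QQ')^{1/3}.$$
In particular, $Q\gg n^{3/2}$ when $Q'/Q$ is bounded.
\end{thm}

\begin{rmk}
We do not claim that Theorem \ref{main} is optimal. Examples in \S 4 show only that its exponent cannot be less than $1$. Our proof uses the Frobenius map throughout and gives nothing for number fields. It does not use any of the recent results on zero-free regions mentioned above. We have not tried to optimize $c$.
\end{rmk}

Several of our tools are borrowed. Lemma \ref{indep}, and the replacement of $\varphi^Q$ by $\varphi$ in Lemma \ref{compare}, come from Bombieri's form \cite{Bo} of Stepanov's method \cite{Ste}. The Wronskian in Lemma \ref{wronskian} is that of St\"ohr and Voloch \cite{SV}, and the inequality drawn from it is a form of the stability of Frobenius direct images, due to Lange and Pauly \cite{LP} and Sun \cite{Su}. What we add is the reflection law of Proposition \ref{reflection}, and its use over two fields.

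\subsection{Notation}
Implied constants depend only on $F$. In particular they do not depend on $K$, on $l$, or on the parameter $r$ below. The letters $r,R,s,S,T$ denote powers of $p$. For $k$-subspaces $U,V$ of a commutative $k$-algebra, $UV$ is the span of all products $uv$, while
$$V^r=\{\varphi^r:\varphi\in V\}.$$
Since $k$ is perfect, $V^r$ is again a $k$-subspace. Dimensions are over $k$ unless another field is shown. A divisor of $F$ is identified with its pullback to $K$, which has $l$ times its degree. We write $\LL(D)$ for the Riemann--Roch space of a divisor $D$ of $K$, and $\Df$ for the different of $K/F$. Except at the start of the proof of Theorem \ref{main}, $K$ has field of constants $k$, so that
\begin{equation}\label{different}
\deg\Df\leq 2g-2+2l\leq l(n+1).
\end{equation}
Standard facts about function fields may be found in \cite{Sti}.

\section{Working with Riemann--Roch spaces}

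\subsection{Preliminaries}
Fix a prime $H$ of $F$, of degree $h$. For real $a\geq0$, put
$$H_a=\lfloor a/h\rfloor H,\qquad L(a)=\LL(H_a),\qquad\Lambda(a)=L(a)\cap F.$$
When $F=\F_q(t)$ and $H=\infty$, the space $\Lambda(a)$ consists of the polynomials of degree at most $a$. We have $L(a)L(b)\subset L(a+b)$ and $L(a)^r\subset L(ra)$. By the Riemann--Roch theorem,
\begin{equation}\label{RR}
a-O(1)\leq\dim\Lambda(a)\leq a+1,\qquad l(a-O(n))\leq\dim L(a)\leq la+1.
\end{equation}

Recall that $[F:F^r]=[K:K^r]=r$. The extension $F/F^r$ is purely inseparable and $K^r/F^r$ is separable, so they are linearly disjoint and
\begin{equation}\label{tensor}
K=F\otimes_{F^r}K^r .
\end{equation}

\begin{lemma}\label{indep}
Let $D$ be a divisor of $K$ with $\deg D\geq0$, and let $V$ be an $F^R$-subspace of $K$. Then
\begin{equation}\label{count}
\dim\big(V\cap\LL(D)\big)\leq\left(\left\lfloor\frac{\deg D}{lR}\right\rfloor+1\right)\dim_{F^R}V.
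\end{equation}
Moreover, the multiplication maps
$$\LL(D)\otimes_kF^R\to K\qquad\text{and}\qquad\Lambda(a)\otimes_kK^R\to K$$
are injective when $\deg D<lR$ and $a<R$ respectively.
\end{lemma}

\begin{proof}
Neither side of (\ref{count}) changes when the constants are extended, so we may take $k$ to be algebraically closed. Choose a prime $P$ of $F$ lying below no prime in the support of $D$. Let $\OO$ be its local ring, $\varpi$ a uniformizer, and $\OO'$ the integral closure of $\OO$ in $K$. Since $\OO'$ is finite over the discrete valuation ring $\OO^R$, the module $V_0=V\cap\OO'$ is free over $\OO^R$ of rank $\dim_{F^R}V$. Hence
$$\dim V_0/\varpi^{jR}V_0=j\dim_{F^R}V.$$
The space $V\cap\LL(D)$ lies in $V_0$. Its intersection with $\varpi^{jR}V_0$ lies in $\LL(D-jRP)$, which is zero as soon as $jlR>\deg D$. This proves (\ref{count}).

If $\deg D<lR$, then (\ref{count}) with $V=\LL(D)F^R$ shows that a basis of $\LL(D)$ is linearly independent over $F^R$. The same argument with $F$ in place of $K$ shows that a basis of $\Lambda(a)$ is linearly independent over $F^R$ when $a<R$. By (\ref{tensor}), it is then linearly independent over $K^R$.
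\end{proof}

We can now define the quantity on which the proof turns. For $8\leq r\leq R$, put
$$M_R=L(R/2)\,F^R\qquad\text{and}\qquad W_r=\Lambda(r/2)\,K^r .$$
These are $F^R$-subspaces of $K$, and $[K:F^R]=lR$. By (\ref{RR}),
\begin{equation}\label{halves}
\dim_{F^R}M_R\leq lR\Big(\frac12+\frac1r\Big),\qquad\dim_{F^R}W_r\leq lR\Big(\frac12+\frac1r\Big).
\end{equation}
We set
$$\theta(R,r)=\frac{\dim_{F^R}(M_R\cap W_r)}{lR}.$$
It is important that this definition does not mention any field $\F_Q$.

\subsubsection{Outline of proof}
Take $F=\F_q(t)$ for illustration. When $t^m$ is viewed as a function on $\F_Q$, raising it to the power $p$ rotates the base $p$ digits of $m$, so we may picture the digits as lying on a circle. The condition that a function has degree at most $Q/2$ concerns the digits at one place on this circle. Its Frobenius twists are the same condition at other places. Two places at distance $\log_pT$ in one direction are at distance $\log_p(Q/T)$ in the other.

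If nearly all fibres of $X$ over $\F_Q$ split, enough of this picture survives for functions on $X(\F_Q)$. The two conditions can then be modelled by $M_R$ and $W_r$ with $R/r=T$, provided that $T$ is much larger than $n^2/Q$. So $\theta$ is nearly unchanged by the reflection $T\mapsto Q/T$. Two such reflections, for $Q$ and $Q'$, compose to give $T\mapsto TQ'/Q$.

On the other hand, we show in \S 3 that $\theta$ falls short of $1/4$ by an amount of order $n/T$ once $T$ is a little larger than $2n$. Starting from $T\asymp n$, we reach a contradiction. The intermediate value $Q/T$ must be much larger than $n^2/Q$, and this is the source of the condition $Q\geq Cn^{3/2}$.

\subsection{A reflection law}
In this subsection, $Q$ is a power of $q$ such that
\begin{equation}\label{split}
N(Q)\geq(1-c)lQ .
\end{equation}
Let $Z$ be the set of points of $X(\F_Q)$ that do not lie above $H$. Then $Z$ is a reduced divisor of $K$, of degree $|Z|\geq(1-c)lQ-lh$. For a subspace $V$ of some $L(a)$, let $\overline V$ be its image in the $k$-algebra of functions from $Z$ to $\F_Q$. The kernel of restriction to $Z$ on $L(a)$ is $\LL(H_a-Z)$, and
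\begin{equation}\label{kernel}
\dim\LL(H_a-Z)\leq\max(0,\,la-|Z|+1).
\end{equation}

On functions from $Z$ to $\F_Q$, the map $\varphi\mapsto\varphi^p$ is a semilinear bijection. It therefore preserves dimensions and intersections of subspaces. Moreover $\varphi^Q=\varphi$. Write $L=L(Q/2)$, and for $T\leq Q$ put
$$I(T)=\frac{\dim\big(\overline L\cap\overline L^{\,T}\big)}{lQ}.$$
Since $\big(\overline L\cap\overline L^{\,Q/T}\big)^T=\overline L^{\,T}\cap\overline L$, we have
\begin{equation}\label{symmetry}
I(Q/T)=I(T).
\end{equation}
For $8\leq r\leq R\leq Q$, let
$$\epsilon_Q(R,r)=\frac1r+\frac nR+\frac RQ+\frac{nr}Q .$$

\begin{lemma}\label{compare}
Assume (\ref{split}), let $8\leq r\leq R\leq Q$, and write $\epsilon=\epsilon_Q(R,r)$. Then
$$\theta(R,r)-O(\epsilon)\leq I(Qr/R)\leq\theta(R,r)+c+O(\epsilon).$$
\end{lemma}

\begin{proof}
We may assume that $\epsilon$ is small, and so that $Q$ is large. Put $S=Q/R$ and $s=Q/r$, and consider the four spaces
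\begin{align*}
A&=L(R/2)\,\Lambda(S-1)^R,& A'&=L(R/2)^S\,\Lambda(S-1),\\
B&=\Lambda(r/2)\,L(s-1)^r,& B'&=\Lambda(r/2)^s\,L(s-1).
\end{align*}
By Lemma \ref{indep}, the dimension of each is the product of the dimensions of its two factors. Thus $\dim A=\dim A'$ and $\dim B=\dim B'$, and by (\ref{RR}) all four dimensions are
\begin{equation}\label{fourdims}
lQ\Big(\frac12+O(\epsilon)\Big).
\end{equation}
Since $\varphi^Q=\varphi$ on $Z$, we have
\begin{equation}\label{rotate}
\overline A^{\,S}=\overline{A'}\qquad\text{and}\qquad\overline B=\overline{B'}^{\,r}.
\end{equation}

We first relate $I(Qr/R)$ to $\overline A\cap\overline B$. The spaces $A'$, $B'$ and $L$ all lie in $L^+=L(Q/2+s)$. Each has codimension $O(\epsilon lQ)$ there, by (\ref{RR}) and (\ref{fourdims}). As $s\leq Q/8$, restriction to $Z$ is injective on $L^+$ by (\ref{kernel}). Replacing a space by a subspace changes the dimension of an intersection by at most the codimension. Hence (\ref{rotate}) gives
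\begin{equation}\label{step1}
\dim(\overline A\cap\overline B)=\dim\big(\overline{A'}\cap\overline{B'}^{\,rS}\big)=lQ\big(I(Qr/R)+O(\epsilon)\big).
\end{equation}

Next we pass from $\overline A\cap\overline B$ to $A\cap B$. By (\ref{rotate}) and the injectivity just noted,
$$\dim\overline A=\dim\overline{A'}=\dim A'=\dim A,$$
and likewise $\dim\overline B=\dim B$. It follows that
$$\dim(\overline A\cap\overline B)-\dim(A\cap B)=\dim(A+B)-\dim(\overline{A+B}).$$
Both $A$ and $B$ lie in $L(Q)$, so (\ref{kernel}) gives
\begin{equation}\label{step2}
0\leq\dim(\overline A\cap\overline B)-\dim(A\cap B)\leq clQ+lh+1.
\end{equation}

Finally we compute $\dim(A\cap B)$. Note that $A\subset M_R$ and $B\subset W_r$. Apply (\ref{count}) with $D=H_Q$, first to $M_R\cap W_r$ and then to $M_R+W_r$. Writing $\theta=\theta(R,r)$ and using (\ref{halves}), we find that
\begin{align*}
\dim(A\cap B)&\leq(S+1)lR\,\theta=lQ\big(\theta+O(\epsilon)\big),\\
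\dim(A+B)&\leq(S+1)lR\Big(1+\frac2r-\theta\Big)=lQ\big(1-\theta+O(\epsilon)\big).
\end{align*}
By (\ref{fourdims}), the left sides add up to $lQ(1+O(\epsilon))$. Therefore
$$\dim(A\cap B)=lQ(\theta+O(\epsilon)).$$
Together with (\ref{step1}) and (\ref{step2}), this proves the lemma.
\end{proof}

\begin{prop}\label{reflection}
Assume (\ref{split}). Let $8\leq r_i\leq R_i\leq Q$ for $i=1,2$, and suppose that
$$\frac{R_1}{r_1}\cdot\frac{R_2}{r_2}=Q.$$
Then
$$|\theta(R_1,r_1)-\theta(R_2,r_2)|\leq c+O\big(\epsilon_Q(R_1,r_1)+\epsilon_Q(R_2,r_2)\big).$$
\end{prop}

\begin{proof}
By (\ref{symmetry}), the numbers $I(Qr_1/R_1)$ and $I(Qr_2/R_2)$ have a common value $I$. By Lemma \ref{compare}, both values of $\theta$ lie in the interval $[I-c,I]$, up to the stated errors.
\end{proof}

\section{The effect of the genus}

\subsection{Estimates for $\theta$}
We now estimate $\theta(R,r)$ when $T=R/r$ is at least of the size of $n$. No assumption is made here about points on $X$. We keep $r\geq8$, and begin with the lower bound.

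\begin{lemma}\label{lower}
For $T\geq2$,
$$\theta(rT,r)\geq\frac14-O\Big(\frac1r+\frac nT\Big).$$
\end{lemma}

\begin{proof}
Let $R=rT$. The space $\Lambda(r/2)L(T/2-1)^r$ lies in $L(R/2)\cap W_r$. By Lemma \ref{indep} and (\ref{RR}), its dimension is at least $lR(\frac14-O(\frac1r+\frac nT))$. By Lemma \ref{indep} again, a basis of it is linearly independent over $F^R$.
\end{proof}

We need to know that a loss of order $n/T$ really occurs, however wildly $K$ is ramified. The first step reduces this to a question about a single Riemann--Roch space.

\begin{lemma}\label{blocks}
There is a constant $C_r\geq2h$, depending only on $F$ and $r$, such that if $T\geq2n+C_r$ and $R=rT$, then
$$M_R\cap W_r=\big(L(R/2)\cap W_r\big)F^R.$$
\end{lemma}

\begin{proof}
Choose finitely many $F^r$-linear maps from $F$ to $F^r$ whose common kernel is $\Lambda(r/2)F^r$. This choice does not involve $K$. By (\ref{tensor}), the maps extend to $K^r$-linear maps from $K$ to $K^r$ with common kernel $W_r$. Write any one of these as $u\mapsto\mu(u)^r$. Then $\mu:K\to K$ is additive, it carries $F$ into $F$, and
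$$\mu(\psi^ru)=\psi\mu(u)\qquad(\psi,u\in K).$$
It also commutes with the trace $\Tr$ from $K$ to $F$. Indeed, if $u=\sum f_i\psi_i^r$ with $f_i\in F$, then $\Tr u=\sum f_i(\Tr\psi_i)^r$. So $\mu(\Tr u)$ and $\Tr\mu(u)$ both equal $\sum\mu(f_i)\Tr\psi_i$.

The curve with function field $F$ is covered by two affine open sets, and the ring of each is a finite module over its $r$th powers. Hence there is an effective divisor $D_0$ of $F$, depending only on $F$ and $r$, such that
$$v_P(f)\geq0\quad\Longrightarrow\quad v_P(\mu(f))\geq-v_P(D_0)$$
for every $f\in F$, every prime $P$ of $F$, and each of our maps $\mu$.

Put $D_1=H_{T/2+h}$, so that $rD_1\geq H_{R/2}$, and let $u\in L(R/2)$. Let $P$ be a prime of $F$ with uniformizer $\varpi$, and put $m=v_P(D_1)$. If $\psi\in K$ is integral above $P$, then so is $\varpi^{rm}\psi^ru$. Therefore
$$\Tr(\psi\mu(u))=\varpi^{-m}\mu\big(\Tr(\varpi^{rm}\psi^ru)\big)$$
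has valuation at least $-v_P(D_0+D_1)$. By the definition of the different, this says that
$$\mu(u)\in\LL(D),\qquad\text{where }D=D_0+D_1+\Df.$$
If $D_0$ has degree $d_0$ as a divisor of $F$, then (\ref{different}) gives
$$\deg D\leq l\big(d_0+T/2+h+n+1\big).$$
We take $C_r=2(d_0+h+2)$, which ensures that $\deg D<lT$.

Now write an element of $M_R\cap W_r$ as $\sum_jf_j^Ru_j$, where $u_j\in L(R/2)$ and the $f_j\in F$ are linearly independent over $k$. Applying $\mu$ gives
$$\sum_jf_j^T\mu(u_j)=0.$$
Since $\LL(D)\otimes_kF^T\to K$ is injective by Lemma \ref{indep}, every $\mu(u_j)$ vanishes. This holds for each $\mu$, so every $u_j$ lies in $W_r$. The reverse inclusion is clear.
\end{proof}

For the second step, we recall two facts from \S 1 of \cite{SV}. Let $w_1,\dots,w_b$ be elements of a function field that are linearly independent over its constants. For a separating variable $x$, let $\partial_x^{(j)}$ be the $j$th Hasse derivative. There is a lexicographically least sequence of integers $0\leq e_1<\dots<e_b$ for which
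$$\Delta_x=\det\big(\partial_x^{(e_i)}w_j\big)\neq0.$$
First, this sequence is the same for every separating variable $z$, and
\begin{equation}\label{chain}
\Delta_z=\Big(\frac{dx}{dz}\Big)^{E}\Delta_x,\qquad\text{where }E=e_1+\dots+e_b.
\end{equation}
Second, if the $w_j$ lie in the Riemann--Roch space of a divisor, then $e_b$ is at most the degree of that divisor.

\begin{lemma}\label{wronskian}
If $T\geq2n+C_r$, then
$$\theta(rT,r)\leq\frac14-\frac n{8T}+O\Big(\frac1r+\frac1T\Big).$$
\end{lemma}

\begin{proof}
Let $w_1,\dots,w_b$ be a basis of $\Lambda(r/2)$, so that $b=r/2+O(1)$. Let $x$ be a separating variable of $F$. It is also one for $K$, and the integers $e_i$ are the same whether they are computed in $F$ or in $K$. Computing them in $F$, we see that $e_b\leq r/2$. Thus $\binom b2\leq E\leq\sum_{j\leq r/2}j$, and
\begin{equation}\label{Esize}
E=\frac{r^2}8+O(r).
\end{equation}

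Let $\Sh$ be the sheaf on $X$ whose sections over an open set are the vectors $(\varphi_1,\dots,\varphi_b)\in K^b$ such that $\sum w_j\varphi_j^r$ is regular on that set. The $w_j$ are linearly independent over $K^r$ by Lemma \ref{indep}. So $\Sh$ is a subbundle of rank $b$ of the direct image of $\OO_X$ under the $r$th power Frobenius map.

We bound its degree. Let $\PP$ be a prime of $K$ with uniformizer $z$, and let the columns of a matrix $\Phi_\PP=(\varphi_{jm})$ be a basis of $\Sh$ at $\PP$. The functions $u_m=\sum_jw_j\varphi_{jm}^r$ are regular at $\PP$, and so are their Hasse derivatives with respect to $z$. Derivatives of order less than $r$ are $K^r$-linear. Hence, by (\ref{chain}),
$$\det\big(\partial_z^{(e_i)}u_m\big)=\Big(\frac{dx}{dz}\Big)^E\Delta_x\,(\det\Phi_\PP)^r$$
is regular at $\PP$. In other words,
$$-r\,v_\PP(\det\Phi_\PP)\leq E\,v_\PP(dx)+v_\PP(\Delta_x).$$
Multiplying by $\deg\PP$ and summing over $\PP$, we obtain
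\begin{equation}\label{degS}
r\deg\Sh\leq E(2g-2).
\end{equation}

As before, let $R=rT$ and $D_1=H_{T/2+h}$. Every $u\in L(R/2)\cap W_r$ is uniquely of the form $\sum w_j\varphi_j^r$, and $(\varphi_j)$ is then a global section of $\Sh(D_1)$ because $rD_1\geq H_{R/2}$. So Lemma \ref{blocks} gives
$$lR\,\theta(R,r)\leq\dim H^0(X,\Sh(D_1)).$$
The bundle $\Sh$ contains the direct sum of $b$ copies of $\OO_X(-H)$, with torsion quotient. On $X$, the divisor $D_1-H$ has degree at least $l(T/2-h)\geq l\,n>2g-2$. Therefore $H^1(X,\Sh(D_1))=0$. The Riemann--Roch theorem, with (\ref{Esize}) and (\ref{degS}), now gives
\begin{align*}
\dim H^0(X,\Sh(D_1))&\leq bl\Big(\frac T2+h\Big)+\Big(\frac{2E}r-b\Big)(g-1)\\
&=\frac{lR}4-\frac{rg}4+O(lT+lr+g).
\end{align*}
Since $g=l(n-1)/2$ and $n\leq T$, the lemma follows on dividing by $lR$.
\end{proof}

\subsection{Proof of Theorem \ref{twofields}}
We shall choose a power $r\geq8$ of $p$ that is large in terms of $F$, and then choose $C$ large in terms of $F$ and $r$. Suppose that (\ref{split}) holds for both $Q$ and $Q'$.

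As $l\geq2$, (\ref{weil}) and (\ref{split}) imply that $Q\ll n^2$. Since $Q\geq Cn^{3/2}$, it follows that $n\gg C^2$, and we may assume that $n\geq20C_r$. Let $T$ be the least power of $p$ with $T\geq2n+C_r$. Then $2n\leq T\leq2.05\,pn$, and in particular
\begin{equation}\label{defect}
\frac n{8T}\geq\frac1{17p}.
\end{equation}

Consider the three pairs
\begin{align*}
(R_1,r_1)&=(rT,\ r),\\
(R_2,r_2)&=\big(r\max(T,Q/T),\ r\max(T^2/Q,1)\big),\\
(R_3,r_3)&=(rTQ'/Q,\ r).
\end{align*}
Their ratios $R_i/r_i$ are $T$, $Q/T$ and $TQ'/Q$. The first two ratios have product $Q$, and the last two have product $Q'$. For large $C$ we have $r\leq T\leq Q/r$. Hence $8\leq r_i\leq R_i$ for each $i$, while $R_1,R_2\leq Q$ and $R_3\leq Q'$. Each of the four quantities
$$\epsilon_Q(R_1,r_1),\quad\epsilon_Q(R_2,r_2),\quad\epsilon_{Q'}(R_2,r_2),\quad\epsilon_{Q'}(R_3,r_3)$$
is
$$\ll\frac1r+r\Big(\frac1n+\frac nQ+\frac{n^3}{Q^2}\Big)\ll\frac1r+\frac rC.$$
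Here the term $rn^3/Q^2$ comes from $nr_2/Q$.

We apply Proposition \ref{reflection} to the first two pairs over $\F_Q$, and to the last two over $\F_{Q'}$. This gives
$$\theta(R_3,r_3)\leq\theta(R_1,r_1)+2c+O\Big(\frac1r+\frac rC\Big).$$
Since $R_3/r_3\geq Cn$, Lemma \ref{lower} shows that the left side is at least $\frac14-O(\frac1r+\frac1C)$. We bound the right side by Lemma \ref{wronskian} and (\ref{defect}), and recall that $2c=1/(20p)$. The result is that
$$\frac1{17p}-\frac1{20p}\ll\frac1r+\frac rC,$$
with an implied constant depending only on $F$. This is false when $r$, and then $C$, are large enough. \qed

\subsection{Proof of Theorem \ref{main}}
Let $\pi(d)$ be the number of primes of $F$ of degree $d$, so that $d\,\pi(d)=q^d+O(q^{d/2})$.

Suppose first that the field of constants of $K$ has degree $m>1$ over $k$. Fix $d$, depending only on $F$, such that $\pi(d)$ and $\pi(d+1)$ are positive. One of $d$ and $d+1$ is not divisible by $m$. Every prime of $K$ above a prime of that degree has residue degree greater than $1$, and we are done.

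Now suppose that $K$ has field of constants $k$. Let $C'\geq C$ be a large constant. Take $Q$ to be the least power of $q$ with $Q\geq C'n^{3/2}$, and $Q'$ the least with $Q'\geq CQ$. By Theorem \ref{twofields}, there is an integer $d$ such that
$$C'n^{3/2}\leq q^d\ll C'n^{3/2}\qquad\text{and}\qquad N(q^d)<(1-c)lq^d.$$
Assume that every prime $\PP$ of $K$ above a prime $P$ of degree $d$ has residue degree $1$. Each such $\PP$ gives $d$ points of $X(\F_{q^d})$. The number of $\PP$ above $P$ is $l-\sum_{\PP\mid P}(e_\PP-1)$, where the ramification indices satisfy $e_\PP-1\leq v_\PP(\Df)$. Therefore, by (\ref{different}),
$$N(q^d)\geq l\,d\,\pi(d)-\deg\Df\geq l\big(q^d-O(q^{d/2})-n-1\big).$$
This is a contradiction when $C'$ is large. Since $n\ll1+l^{-1}\log d_K$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{residue}}
Let $N_F(Q)$ be the number of $\F_Q$-points on the curve with function field $F$. From the definition of the zeta function,
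$$\log(\kappa_F\log q)=\sum_{d\geq1}\frac{N_F(q^d)-q^d}{dq^d},\qquad\log\frac{\kappa_K}{\kappa_F}=\sum_{d\geq1}\frac{N(q^d)-N_F(q^d)}{dq^d}.$$
Let $J=\lfloor2\log_qn\rfloor$. Since $N_F(q^d)=q^d+O(q^{d/2})$, the first identity gives
\begin{equation}\label{mertens}
\sum_{d\leq J}\frac{N_F(q^d)}{dq^d}=\log\big(e^\gamma\kappa_FJ\log q\big)+O\Big(\frac1J\Big).
\end{equation}

In the second identity, the terms with $d>J$ contribute $O(l/J)$ by (\ref{weil}). For every $d$ we have the trivial bound
$$N(q^d)-N_F(q^d)\leq(l-1)N_F(q^d).$$
By Theorem \ref{twofields}, all but $O(1)$ of the integers $d$ in $(3J/4,J]$ satisfy the stronger bound
$$N(q^d)-N_F(q^d)\leq(l-1)N_F(q^d)-clq^d+O(lq^{d/2}).$$
The sum of $1/d$ over these integers is $\log\frac43+O(1/J)$. Using (\ref{mertens}) and $J\log q\leq2\log n$, we conclude that
$$\log\frac{\kappa_K}{\kappa_F}\leq(l-1)\log\big(2e^\gamma\kappa_F\log n\big)-cl\log\frac43+O\Big(\frac l{\log n}\Big).$$
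As $l-1\leq l\leq2(l-1)$, this is the required bound. \qed

\section{Artin--Schreier fields}

We finish with examples that mark the limits of these results. Let $F=\F_q(t)$, and let $f\in\F_q[t]$ have positive degree prime to $p$. The equation
$$y^p-y=f(t)$$
defines an extension $K$ of degree $p$ and genus $(p-1)(\deg f-1)/2$, totally ramified at infinity. Thus $n\leq\deg f$. If $f(\alpha)$ has trace zero from $\F_Q$ to $\F_q$ for every $\alpha\in\F_Q$, then $N(Q)=pQ+1$.

\subsection{One field}
Let $Q=q^d$ with $d\geq4$, and let $a=\lfloor d/2\rfloor-1$. The two terms of
$$f=t^{1+q^a}-t^{1+q^{d-a}}$$
take conjugate values on $\F_Q$. So $N(Q)=pQ+1$, although $n\ll\sqrt Q$. Curves of this type are well known (see \cite{GV}). They show that the second field in Theorem \ref{twofields} cannot be dropped.

\subsection{Proof of Theorem \ref{sharp}}
For two fields, we use exponents with three nonzero digits. For positive integers $a$ and $b$, write
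$$[a,b]=t^{1+q^a+q^{a+b}}.$$
If $a+b<m$, then $[a,b]^{q^{m-a}}$ and $[b,m-a-b]$ agree as functions on $\F_{q^m}$. Hence
\begin{equation}\label{sametrace}
[a,b]\ \text{ and }\ [b,m-a-b]\ \text{ have the same trace on }\F_{q^m}.
\end{equation}

Write $Q=q^d$ and $Q'=q^{d+e}$, so that $e\geq1$ and $d-e\geq6$. Choose distinct positive integers $u,v,w$, each equal to $(d-e)/3+O(1)$, with $u+v+w=d-e$. Put
$$f=[u,v+e]-[v+e,w]+[w,u+e]-[u+e,v]+[v,w+e]-[w+e,u].$$
By (\ref{sametrace}) with $m=d$, the traces on $\F_Q$ cancel between the first and second terms, the third and fourth, and the fifth and sixth. With $m=d+e$, the traces on $\F_{Q'}$ cancel between the second and third terms, the fourth and fifth, and the sixth and first. So $f$ has trace zero on both fields.

The six monomials are distinct, because $u,v,w$ are distinct and $e\geq1$. Their exponents are all congruent to $1$ modulo $p$. Thus $\deg f$ is prime to $p$, and
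$$n\leq\deg f\ll q^{2(d-e)/3+e}=(QQ')^{1/3}.$$
This proves the theorem. \qed

\subsection{All small primes}
Let $G$ be the product of all monic irreducible polynomials of degree at most $m$, and let $P_0$ be irreducible of degree $\deg G+1$. In the extension $y^p-y=G/P_0$, every prime of degree at most $m$ splits completely, including the infinite one. The genus is $(p-1)\deg G\ll q^m$. Hence $\N\gg n$ for these fields.

The best exponent in Theorem \ref{main} therefore lies between $1$ and $3/2$. By Theorem \ref{sharp}, splitting over two fields $\F_Q$ and $\F_{Q'}$ of comparable size is not enough to lower it further.

\end{document}
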